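\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\Pra}{\mathrm{Pr}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Steady States near Stratified Couette Flow]{On the Failure of Global
Stability of Stratified Couette Flow for the Boussinesq Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that stably stratified Couette flow is not globally stable in the 2D
Boussinesq equations with full dissipation. For every Richardson number
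$0<\alpha<\alpha_*=0.8096\dots$, all large Prandtl numbers and all large
Reynolds numbers we construct non-laminar steady states, both between no-slip
walls and in the infinite periodic channel. This range extends well beyond the
Miles-Howard value $1/4$.

The first part concerns the linearized problem without thermal diffusion, with
a family of jump conditions at the critical layer. We compute the transmission
coefficient which determines its neutral modes.

The second part shows that, as the amplitude of a wave increases, the nonlinear
temperature equation passes from one of these jump conditions to another. The
Leray-Schauder degree changes sign in between, which yields the steady states.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

The two-dimensional Boussinesq equations describe a viscous fluid with velocity
$v$ and pressure $p$, on which a temperature $\Theta$ acts through buoyancy:
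\begin{align}
\label{eq:B}
\begin{split}
\dt v+v\cdot\nabla v+\nabla p&=\nu\Delta v+\Theta e_2,\\
\dt\Theta+v\cdot\nabla\Theta&=\eta\Delta\Theta,\\
\nabla\cdot v&=0.
\end{split}
\end{align}
Here $\nu,\eta>0$ and all functions, including $p$, are $2\pi$-periodic in $x$.
We work either in the infinite channel $\T\times\R$, or in the finite channel
$\T\times(-1,1)$ with the no-slip conditions $v=(\pm1,0)$, $\Theta=\pm\alpha$ at
$y=\pm1$. In both cases Couette flow with hydrostatic balance,
\begin{align}
\label{eq:laminar}
v=(y,0),\quad \Theta=\alpha y,
\end{align}
is a stationary solution, which we call \emph{laminar}. Its Reynolds number is
$1/\nu$, its Prandtl number is $\Pra=\nu/\eta$ and its Richardson number is
$\alpha$. We take $\alpha>0$, so that the stratification is stable. The theorem
of Miles and Howard \cite{Mil61,How61} excludes growing modes of any inviscid
shear flow whose Richardson number is everywhere at least $1/4$.

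Zillinger \cite{Zil21} proved that \eqref{eq:laminar} is linearly stable on
$\T\times\R$ and, under conditions on the parameters, that small perturbations
are damped in the nonlinear problem. He asked how small the perturbations have
to be. A more basic question is whether anything persists beyond such a
threshold. For the Navier-Stokes equations on $\T\times\R$ nothing does. The
enstrophy of a perturbation is dissipated whatever its size, so a threshold only
marks the end of the linear regime. One might expect a stable stratification to
preserve this property. We show that it does not.

The following works are related to this problem:
\begin{itemize}
\item The admissible size of perturbations has been improved many times, see
\cite{DWZ21,MZZ23,ZZZ26} for $\alpha=0$ and \cite{ZZ23,Kno25,RW25} for
$\alpha>1/4$. In the latter case Knobel \cite{Kno25} and Ren and Wei \cite{RW25}
reach the size $\nu^{1/3}$ in Sobolev spaces, for comparable $\nu$ and $\eta$.
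For $\eta=0$ see \cite{MSZ22}.
\item Growth of perturbations is known in the inviscid problem on long but
finite time intervals \cite{BBCD23}, and in linearized problems with $\eta=0$
\cite{Zil23}. The Euler equations have steady cat's eyes near Couette flow
\cite{LZ11}. These results give no motion that is sustained against positive
viscosity and diffusivity.
\item Non-laminar steady states of \emph{three-dimensional} Couette flow have
been computed numerically, without \cite{Nag90} and with \cite{LEK20}
stratification. In two dimensions and without stratification, the numerical
search in \cite{Rin07} found none, and global stability between no-slip walls has
been verified for moderate Reynolds numbers \cite{FGC22}.
\item Closest to our result are the computations of Parker, Caulfield and
Kerswell \cite{PCK19,PCK21}. For a forced $\tanh$ shear layer they find steady
two-dimensional billows at Richardson numbers above $1/4$, and above $1/2$ for
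$\Pra=3$ and $7$. The role of large Prandtl numbers is also visible in the formal
expansions of Churilov and Shukhman \cite{CS87}.
\item The idea that a nonlinear critical layer removes the phase jump of linear
theory, and so permits new neutral waves, is due to Benney and Bergeron
\cite{BB69} and Davis \cite{Dav69}. It was developed by formal asymptotics in
\cite{KM70,Hab72}. We prove a version of it for the temperature.
\end{itemize}

We address three questions:
\begin{itemize}
\item Does every solution of \eqref{eq:B} return to a laminar state?
\item If not, does the Miles-Howard condition restore this property?
\item How close to \eqref{eq:laminar} can a solution stay without being damped?
\end{itemize}

\subsection{Main Results}

We write perturbations of \eqref{eq:laminar} as
\begin{align*}
v=(y,0)+u,\quad u=(\psi_y,-\psi_x),\quad \omega=\Delta\psi,\quad
\Theta=\alpha(y+\theta),
\end{align*}
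and denote the $x$-average of a function $f$ by $f_=$ and $f-f_=$ by $f_{\neq}$.
Let
\begin{align*}
\alpha_*:=\frac14+\frac{9}{\pi^2}\log^2\Big(\frac{\sqrt3+\sqrt7}{2}\Big)
=0.8096\dots
\end{align*}

\begin{thm}
\label{thm:main}
Let $0<\alpha<\alpha_*$. There are constants $\nu_0,\Pra_0,c,C>0$, depending
only on $\alpha$, such that the following holds whenever $0<\nu\le\nu_0$ and
$\Pra=\nu/\eta\geq\Pra_0$.

Both in the no-slip channel and on $\T\times\R$, the equations \eqref{eq:B} have
at least $c\nu^{-1/2}$ smooth steady solutions whose velocities depend on $x$ and
have pairwise different minimal periods. Each of them satisfies
\begin{gather*}
c\,\nu^{1/4}\Pra^{-2/3}\le\|\omega\|_{L^2}\le C\nu^{1/4}\Pra^{-2/3},\\
\|\nabla\theta\|_{L^2}\le C\nu^{1/4}\Pra^{-1/6},\qquad
\|u_=\|_{L^\infty}\le C\nu^{1/2}\Pra^{-4/3}.
\end{gather*}
Moreover, $\omega,\nabla\theta\in H^N$ for every $N$.
\end{thm}

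On $\T\times\R$ the averages $u_=$ and $\theta_=$ need not decay at infinity. The
next statement shows that the laminar state is nevertheless locally attracting
in the norms used above, for all values of the parameters.

\begin{prop}
\label{prop:local}
Let $\alpha,\nu,\eta>0$ and
$S:=\|\omega\|_{L^2}+\|\nabla\theta\|_{L^2}+\|u_=\|_{L^\infty}$. There are
$\epsilon,c,C>0$ such that every smooth solution on $\T\times\R$ with
$\omega,\nabla\theta\in C_tH^2$, $u\in C_tL^\infty$ and $S(0)\le\epsilon$
satisfies
\begin{align*}
S(t)\le CS(0),\qquad
\|\omega_{\neq}(t)\|_{L^2}+\|\nabla\theta_{\neq}(t)\|_{L^2}\le Ce^{-ct}S(0).
\end{align*}
\end{prop}

We point out the following features and limitations:
\begin{itemize}
\item To our knowledge, Theorem \ref{thm:main} is the first proof that viscous,
diffusive, stably stratified Couette flow is not globally stable in two
dimensions. In this parameter range no damping theorem can hold without a
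smallness condition, even if $\alpha>1/4$.
\item On $\T\times\R$ the transition is subcritical by Proposition
\ref{prop:local}. It is caused by the \emph{stable} stratification, since there
are no such states without buoyancy.
\item The steady states converge to \eqref{eq:laminar} in the above norms both
as $\nu\downarrow0$ at fixed $\Pra$ and as $\eta\downarrow0$ at fixed $\nu$. Their
wavelength is of order $\nu^{1/2}$, so they do not conflict with threshold
theorems in higher Sobolev norms.
\item The constant $\Pra_0$ does not depend on the Reynolds number, but it is
obtained by compactness and is not explicit. We make no claim for moderate
Prandtl numbers, for $\alpha\ge\alpha_*$, or about the stability of the new
states.
\end{itemize}

The mechanism is a feedback loop. A temperature wave tilted against the shear
excites a flow, is swung around by the shear, and leaves as a trailing wave with
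its amplitude multiplied by a factor $\Lambda$. At small amplitude the trailing
wave is lost to diffusion. If the flow has closed streamlines on which the
temperature is homogenized, it is instead returned as a leading wave with the
opposite sign. The loop can therefore sustain itself if $\Lambda<-1$.

The article has three further sections:
\begin{itemize}
\item In Section \ref{sec:linear} we define $\Lambda$ and show that it takes
values below $-1$ if $0<\alpha<\alpha_*$.
\item In Section \ref{sec:nonlinear} we construct steady states in wide channels
at a fixed viscosity.
\item In Section \ref{sec:final} we deduce Theorem \ref{thm:main} by scaling and
prove Proposition \ref{prop:local}.
\end{itemize}

\subsection{Notation}

Let $\Omega_L=\T\times(-L,L)$ for $2\le L\le\infty$, and let $\|\cdot\|$ denote
the $L^2$ norm. We write $f=\sum_kf_k(y)e^{ikx}$ and
$\hat f_k(\xi)=\int f_ke^{-iy\xi}dy$. With $\{f,g\}=f_yg_x-f_xg_y$, the steady
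equations are
\begin{align}
\label{eq:psi}
A\psi:=\nu\Delta^2\psi-y\Delta\psi_x&=\{\psi,\Delta\psi\}+\alpha\theta_x,\\
\label{eq:theta}
y\theta_x+\{\psi,\theta\}-\eta\Delta\theta&=\psi_x.
\end{align}
We look for solutions such that $\psi$ is even and $\theta$ is odd under
$(x,y)\mapsto(-x,-y)$. Accordingly, we use the real Hilbert space
\begin{align*}
X_L=\{f\in H^2_0(\Omega_L):\ f_==0,\ f(-x,-y)=f(x,y)\},\qquad
\|f\|_X=\|\Delta f\|.
\end{align*}
Extending by zero, we regard $X_L$ as a subspace of $X_\infty$. We abbreviate
$\|f\|_*=\|f\|_{H^{7/4}(\T\times\R)}$. The Sobolev and trace inequalities give
\begin{align}
\label{eq:sob}
\|f\|_{L^\infty}+\|\nabla f\|_{L^4}+\sup_y\|\nabla f(\cdot,y)\|_{L^2(\T)}
\lesssim\|f\|_*\lesssim\|f\|_X.
\end{align}
The set $\mathcal D$ consists of those $f\in X_\infty$ which are smooth and
compactly supported and have finitely many modes in $x$. We fix a smooth even
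function $\zeta$ with $\zeta=0$ on $[-1,1]$ and $\zeta=1$ outside $[-2,2]$. In
Sections \ref{sec:linear} and \ref{sec:nonlinear}, implicit constants do not
depend on $L$ or $\eta$.

\section{The Linearized Problem with a Critical Layer}
\label{sec:linear}

If we drop the nonlinear and diffusive terms in \eqref{eq:theta}, we obtain
$y\theta_x=\psi_x$. This determines $\theta_x$ only up to a Dirac mass on the
critical layer $y=0$. For a sequence $\mu=(\mu_k)_{k\ge1}$ in $[0,1]$ we thus
define
\begin{align}
\label{eq:P}
P_\mu\phi:=\mathrm{p.v.}\frac{\phi_x}{y}
-\pi\delta_0(y)\sum_{k\ne0}\mu_{|k|}|k|\phi_k(0)e^{ikx}.
\end{align}
We write $P_1$ and $P_0$ for the constant sequences. The operator $P_1$ will
describe a layer dominated by diffusion, and $P_0$ a layer dominated by the
nonlinearity.

For $\phi,f\in X_\infty$ the function $j(y)=\int_\T\phi_xf\,dx$ is odd and
satisfies
\begin{align}
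\label{eq:j}
\|j\|_{L^1}+\|j\|_{C^{1/2}}\lesssim\|\phi\|_X\|f\|_*.
\end{align}
Hence $\int j/y\,dy$ converges absolutely, and together with \eqref{eq:sob} we
obtain
\begin{align}
\label{eq:Pbound}
|\langle P_\mu\phi,f\rangle|\lesssim\|\phi\|_X\|f\|_*.
\end{align}
In this section we study the equation $A\phi=\alpha P_\mu\phi$ on $\T\times\R$.

\subsection{The Transmission Coefficient}

After a Fourier transform this equation will reduce to
\begin{align}
\label{eq:ode}
W'+\nu(1+t^2)W=\alpha g,\qquad g'=-\frac{W}{1+t^2},\qquad t\in\R,
\end{align}
which describes the evolution of a single sheared wave.

\begin{lem}
\label{lem:ode}
For $\alpha\in\mathbb C$ and $\re\nu>0$, the bounded solutions of \eqref{eq:ode}
are the multiples of a single solution with $g(-\infty)=1$. The number
$\Lambda(\nu):=g(+\infty)$ is holomorphic in $(\alpha,\nu)$ and tends to $1$ as
$\nu\to+\infty$.
\end{lem}

\begin{proof}
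Let $G(t,\tau)=\exp(-\nu\int_\tau^t(1+s^2)ds)$. The homogeneous solution $G(t,0)$
is unbounded as $t\to-\infty$. Thus a bounded solution satisfies
$W(t)=\alpha\int_{-\infty}^tG(t,\tau)g(\tau)d\tau$ and
\begin{align*}
g(t)=g(-\infty)-\alpha\int_{-\infty}^t
\Big(\int_\tau^t\frac{G(s,\tau)}{1+s^2}\,ds\Big)g(\tau)\,d\tau.
\end{align*}
The kernel is bounded, uniformly in $t$, by a function of $\tau$ whose integral
is at most $\pi/\re\nu$. Hence the Volterra series converges locally uniformly in
$(\alpha,\nu)$, the solution is unique, and
$|\Lambda-1|\le e^{\pi|\alpha|/\re\nu}-1$.
\end{proof}

\begin{prop}
\label{prop:Lambda}
If $0<\alpha\le1/4$, then $\Lambda(\nu)\to-\infty$ as $\nu\downarrow0$. If
$\alpha>1/4$, then
\begin{align}
\label{eq:liminf}
\liminf_{\nu\downarrow0}\Lambda(\nu)=-\frac{2(w^2-w+1)}{(w-1)(w^2+2)},
\end{align}
where $w=\sqrt{1+4\sinh^2\gamma}$ and $\gamma=\frac\pi3\sqrt{\alpha-1/4}$. This
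number is less than $-1$ if and only if $\alpha<\alpha_*$.
\end{prop}

As in the inviscid problem \cite{YL18,Zil21}, we use hypergeometric functions.
The connection formulas are those of \cite[\S13.2, \S13.7, \S15.8]{DLMF}.

\begin{proof}
Write $\alpha=\frac14-\sigma^2$ and $\lambda_\pm=-\frac12\pm\sigma$. We allow
complex $\sigma\neq0$ with $r:=|\re\sigma|<\frac12$, and claim that
\begin{align}
\label{eq:asymp}
\Lambda(\nu)=\frac{1}{2\sin(\pi\sigma)\sin(\pi\sigma/3)}
+\sum_\pm K(\pm\sigma)\Big(\frac3\nu\Big)^{\pm2\sigma/3}+O(\nu^{1/15})
\end{align}
locally uniformly in $\sigma$, where
\begin{align*}
K(\sigma)=q(\sigma)
\frac{\Gamma(\frac{2\sigma}3)\Gamma(1+\frac{2\sigma}3)}
{\Gamma(\frac\sigma3-\frac16)\Gamma(\frac\sigma3+\frac76)},\qquad
q(\sigma)=\frac{\sigma4^\sigma\Gamma(\sigma)^2}{\Gamma(\frac12+\sigma)^2}.
\end{align*}

\underline{A model system:}
Let $t_0=\nu^{-1/5}$. For $|t|\le t_0$ we replace $\nu$ by $0$ in \eqref{eq:ode}.
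For $|t|\ge t_0$ we use the system which, in the variable $s=(t^3+3t)^{1/3}$,
reads
\begin{align}
\label{eq:outer}
W_s+\nu s^2W=\alpha g,\qquad g_s=-W/s^2.
\end{align}
We have $ds/dt=(1+t^2)/s^2$ and $s^2=t^2+O(1)$. So in the variable $t$, passing
to \eqref{eq:outer} changes the coefficient $\alpha$ by $O(t^{-2})$, changes
$(1+t^2)^{-1}$ by $O(t^{-4})$, and leaves the damping term unchanged.

In the middle region $((1+t^2)g')'+\alpha g=0$. This equation has the even and
odd solutions
\begin{align*}
F\big(\tfrac14-\tfrac\sigma2,\tfrac14+\tfrac\sigma2;\tfrac12;-t^2\big),\qquad
tF\big(\tfrac34-\tfrac\sigma2,\tfrac34+\tfrac\sigma2;\tfrac32;-t^2\big).
\end{align*}
For $t>0$ they are combinations of two solutions $t^{\lambda_\pm}(1+O(t^{-2}))$,
with respective coefficients
\begin{align*}
e_\pm=\frac{\sqrt\pi\,\Gamma(\pm\sigma)}{\Gamma(\frac14\pm\frac\sigma2)^2},\qquad
o_\pm=\frac{\sqrt\pi\,\Gamma(\pm\sigma)}{2\Gamma(\frac34\pm\frac\sigma2)^2}.
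\end{align*}
The reflection and duplication formulas give
\begin{align*}
e_+o_--e_-o_+=-\frac1{2\sigma},\quad
e_+o_-+e_-o_+=-\frac1{2\sigma\sin\pi\sigma},\quad
\pm4\sigma e_\pm o_\pm=q(\pm\sigma).
\end{align*}
Hence the solution with coefficients $c_\pm$ of $|t|^{\lambda_\pm}$ at $-\infty$
has at $+\infty$ the coefficients
\begin{align}
\label{eq:connect}
d_\pm=\pm\frac{c_\pm}{\sin\pi\sigma}+q(\pm\sigma)c_\mp.
\end{align}

In the outer regions let $z=\nu s^3/3$ and $a_\pm=\lambda_\pm/3$. Then
\eqref{eq:outer} becomes
\begin{align*}
(z\p_z-a_+)(z\p_z-a_-)g+z^2\p_zg=0.
\end{align*}
In terms of Kummer's functions $M$ and $U$, it has the solutions
\begin{align*}
g_\pm=|z|^{a_\pm}M(a_\pm,1\pm\tfrac{2\sigma}3,-z)=|z|^{a_\pm}(1+O(z)),\qquad
g_\pm(+\infty)=\frac{\Gamma(1\pm\frac{2\sigma}3)}{\Gamma(1-a_\mp)}.
\end{align*}
For $z<0$, the bounded solution with $g(-\infty)=1$ is
\begin{align*}
|z|^{a_+}U(a_+,1+\tfrac{2\sigma}3,|z|)
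=\sum_\pm\frac{\Gamma(\mp\frac{2\sigma}3)}{\Gamma(a_\mp)}g_\pm.
\end{align*}
Matching the coefficients of $|t|^{\lambda_\pm}$ at $\pm t_0$ thus gives
\begin{align}
\label{eq:match}
c_\pm=\Big(\frac\nu3\Big)^{a_\pm}\frac{\Gamma(\mp\frac{2\sigma}3)}{\Gamma(a_\mp)},
\qquad
g(+\infty)=\sum_\pm d_\pm\Big(\frac\nu3\Big)^{-a_\pm}
\frac{\Gamma(1\pm\frac{2\sigma}3)}{\Gamma(1-a_\mp)}.
\end{align}
We insert \eqref{eq:connect}. The terms containing $q$ give the sum in
\eqref{eq:asymp}. By the reflection formula, the other two add up to
\begin{align*}
-\frac{\sin\pi a_++\sin\pi a_-}{\sin(\pi\sigma)\sin(2\pi\sigma/3)}
=\frac1{2\sin(\pi\sigma)\sin(\pi\sigma/3)}.
\end{align*}

\underline{The error:}
Let $h(t)=\min(\sqrt{1+t^2},\nu^{-1/3})$, and measure $(g,W)$ at time $t$ by
$|g|+|W|/h(t)$. In these norms the model propagator from $\tau$ to $t\ge\tau$ is
bounded by
\begin{align}
\label{eq:propagator}
C\,\frac{m(t)}{m(\tau)},\qquad m(t)=h(t)^{-\frac12+r\sgn t}.
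\end{align}
On $|t|\le\nu^{-1/3}$ this follows from the above fundamental systems. Indeed,
for $1\le|t|\le\nu^{-1/3}$ their matrices are
$\mathrm{diag}(|t|^{\lambda_+},|t|^{\lambda_-})$, multiplied on the left by a
bounded matrix with bounded inverse. On each half line $|t|\ge\nu^{-1/3}$ we
rescale \eqref{eq:outer} to $\nu=1$ and $|s|\gtrsim1$, and use
\begin{align*}
\p_s(|g|^2+|W|^2)\le C|g||W|-2s^2|W|^2\le C's^{-2}|g|^2.
\end{align*}

The coefficient matrices of \eqref{eq:ode} and of the model differ in norm by
$O(\nu(1+t^2))$ for $|t|\le t_0$ and by $O(t^{-2}/h(t))$ for $|t|\ge t_0$. The
integral of this difference is $O(\nu t_0^3+t_0^{-2}+\nu^{2/3})=O(\nu^{2/5})$.
Matching coefficients as in \eqref{eq:match}, instead of values, amounts to
inserting matrices $\mathrm{Id}+O(\nu t_0^3+t_0^{-2})$ at $\pm t_0$. By Duhamel's
formula and \eqref{eq:propagator}, the total error in $g(+\infty)$ is therefore
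\begin{align*}
O\Big(\nu^{2/5}\frac{m(+\infty)}{m(-\infty)}\Big)=O(\nu^{2/5-2r/3})=O(\nu^{1/15}).
\end{align*}
This proves \eqref{eq:asymp}.

\underline{The sign:}
If $0<\alpha<1/4$, we take $\sigma\in(0,\frac12)$. Then
$\Gamma(\frac\sigma3-\frac16)<0$, so $K(\sigma)<0$ and $\Lambda\to-\infty$.

Near $\sigma=0$ the function $\sigma^2K(\sigma)$ is holomorphic, with value
$-3/(4\pi^2)$ at $0$. The explicit part of \eqref{eq:asymp} is even in $\sigma$,
and its double poles cancel. It is thus holomorphic at $0$, where it equals
$-\frac1{3\pi^2}\log^2\nu+O(|\log\nu|)$. By the maximum principle on a small
circle, the error bound also holds at $\sigma=0$. This covers $\alpha=1/4$.

If $\alpha>1/4$, we take $\sigma=3i\gamma/\pi$. The first term of
\eqref{eq:asymp} is then $-(2\sinh\gamma\sinh3\gamma)^{-1}$, and
$K(-\sigma)=\overline{K(\sigma)}$. By the reflection formula,
\begin{align*}
|K(\sigma)|^2=\cot^2(\pi\sigma)
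\frac{\sin\pi a_+\sin\pi a_-}{\sin^2(2\pi\sigma/3)}
=\coth^2(3\gamma)\frac{w^2}{4\sinh^22\gamma}.
\end{align*}
The phase of $(3/\nu)^{2\sigma/3}$ takes every value along a sequence
$\nu\downarrow0$. Since $\cosh3\gamma=w^2\cosh\gamma$ and
$4\sinh\gamma\sinh3\gamma=(w^2-1)(w^2+2)$, the lower limit equals
\begin{align*}
-\frac{1+w^3}{2\sinh\gamma\sinh3\gamma}=-\frac{2(1+w^3)}{(w^2-1)(w^2+2)},
\end{align*}
which is \eqref{eq:liminf}. It is less than $-1$ exactly if $(w-2)(w^2-w+2)<0$.
This means $\sinh\gamma<\sqrt3/2$, that is, $\alpha<\alpha_*$.
\end{proof}

\subsection{Neutral Modes}

From now on we fix $0<\alpha<\alpha_*$.

\begin{cor}
\label{cor:I}
There is an interval $I=[\nu_1,\nu_2]$, $0<\nu_1<\nu_2$, such that every
$\nu\in I$ satisfies $\Lambda(\nu)<-1$ and $\Lambda(\nu k^2)>-1$ for all integers
$k\ge2$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:ode} and Proposition \ref{prop:Lambda}, the number
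$\bar\nu=\sup\{\nu:\Lambda(\nu)<-1\}$ is positive and finite, and $\Lambda+1$ has
only finitely many zeros in $[\bar\nu,\infty)$. From the non-empty open set
$\{\nu\in(\bar\nu/4,\bar\nu):\Lambda(\nu)<-1\}$ we remove the finitely many
points for which some $\nu k^2$ is such a zero. We choose $I$ in what remains.
\end{proof}

\begin{lem}
\label{lem:kernel}
Let $\nu\in I$.
\begin{enumerate}
\item Suppose that $\mu=(1,1,\dots)$ or $\mu=(0,\tau,\tau,\dots)$ with
$\tau\in[0,1]$. If $\phi\in X_\infty$ solves $A\phi=\alpha P_\mu\phi$, then
$\phi=0$.
\item If $\chi\in X_\infty$ solves
$A\chi=\alpha P_1\chi+2\pi\alpha\cos(x)\delta_0(y)$, then
$\chi_1(0)=\frac12(1-\Lambda(\nu))>1$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $k\ge1$. The Fourier transform of the $k$-th mode of $P_\mu\phi$ is the
bounded function
\begin{align*}
g(\xi)=\frac k2\int\big(\sgn(\xi-\xi')-\mu_k\big)\hat\phi_k(\xi')\,d\xi'.
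\end{align*}
With $W=(k^2+\xi^2)\hat\phi_k\in L^2$, the equation reads
\begin{align*}
\nu(k^2+\xi^2)W-k\p_\xi W=\alpha g,\qquad \p_\xi g=k\hat\phi_k.
\end{align*}
In the variable $t=-\xi/k$ this is \eqref{eq:ode} with $\nu k^2$ in place of
$\nu$. Since $W\in L^2$, it does not contain the growing homogeneous solution, so
it is bounded. Moreover,
\begin{align*}
g|_{t=-\infty}=\pi k(1-\mu_k)\phi_k(0),\qquad
g|_{t=+\infty}=-\pi k(1+\mu_k)\phi_k(0).
\end{align*}
Lemma \ref{lem:ode} therefore gives
\begin{align*}
\big((1-\mu_k)\Lambda(\nu k^2)+1+\mu_k\big)\phi_k(0)=0.
\end{align*}
The first factor does not vanish, by Corollary \ref{cor:I}. So
$g|_{t=-\infty}=0$, and $\phi_k=0$.

In (2) we take $k=1$, and the source adds the constant $\pi$ to $g$. Then
$g|_{t=-\infty}=\pi$ and $g|_{t=+\infty}=\pi-2\pi\chi_1(0)$, and their quotient
is $\Lambda(\nu)$.
\end{proof}

\section{The Nonlinear Problem in a Wide Channel}
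\label{sec:nonlinear}

We now keep $\nu$ in $I$, and take the channel wide and the diffusivity small.
For $L<\infty$ we impose $u=0$ and $\theta=0$ at $y=\pm L$.

\begin{thm}
\label{thm:wide}
There are $L_0,\eta_0,c,C>0$ such that for all $\nu\in I$, $0<\eta\le\eta_0$ and
$L_0\le L\le\infty$, the equations \eqref{eq:psi}, \eqref{eq:theta} have a smooth
solution on $\Omega_L$ with periodic pressure and
$\omega,\nabla\theta\in\bigcap_NH^N$. It satisfies
\begin{gather*}
c\eta^{2/3}\le\|\omega_{\neq}\|\le C\eta^{2/3},\qquad
\|\nabla\theta\|\le C\eta^{1/6},\qquad
\|u_=\|_{L^\infty}+\|\omega_=\|\le C\eta^{4/3},
\end{gather*}
and, with $\phi=\psi_{\neq}$,
\begin{align}
\label{eq:production}
\nu\|\Delta\phi\|^2\le\int\phi_x\phi_y.
\end{align}
\end{thm}

\subsection{Reduction and Degree Argument}

Let $L<\infty$. We use $\phi\in X_L$ as the only unknown. Let
$Q=-(\phi_x\phi_y)_=$, let $\bar Q$ be its mean over $(-L,L)$, and define
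\begin{align*}
U(y)=\frac1\nu\int_0^y(Q-\bar Q),\qquad \psi=\phi+\int_0^yU.
\end{align*}
Since $Q$ is even, $U$ is odd and $U(\pm L)=0$. Moreover $\nu U''=Q'$. This is the
$x$-average of the horizontal momentum equation with a periodic pressure, and its
derivative is the $x$-average of \eqref{eq:psi}.

The transport terms in \eqref{eq:theta} are skew-symmetric. By the Lax-Milgram
lemma, \eqref{eq:theta} thus has a unique solution
$\theta=\theta[\phi]\in H^1_0(\Omega_L)$. It depends continuously on $\phi$, is
odd under $(x,y)\mapsto(-x,-y)$, and satisfies
\begin{align}
\label{eq:energytheta}
\eta\|\nabla\theta\|^2=-\int\theta_x\phi.
\end{align}
It remains to solve
\begin{align}
\label{eq:reduced}
A\phi=N(\phi)+\alpha\theta[\phi]_x\quad\text{in }X_L',
\end{align}
where
\begin{align*}
\langle A\phi,f\rangle=\int\Delta\phi\,(\nu\Delta f+yf_x),\qquad
\langle N(\phi),f\rangle=-\int\Delta\psi\,\{\psi,f\}.
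\end{align*}
By symmetry, a solution of \eqref{eq:reduced} solves \eqref{eq:psi} against all
test functions. It is smooth by elliptic regularity.

Throughout we write
\begin{align*}
\rho=\|\phi\|_X,\qquad \ell=\max(\rho^{1/2},\eta^{1/3}).
\end{align*}
The length $\ell$ is the width of the critical layer. For $\rho\le1$,
\eqref{eq:sob} gives $\|Q\|_{L^1}+\|Q\|_{L^2}\lesssim\rho^2$. Hence
\begin{align}
\label{eq:N}
\|U\|_{L^\infty}+\|U'\|\lesssim\rho^2,\qquad
\sup_y\|\nabla\psi(\cdot,y)\|_{L^2(\T)}\lesssim\rho,\qquad
|\langle N(\phi),f\rangle|\lesssim\rho^2\|f\|_*.
\end{align}

The main step is the following description of the temperature.

\begin{prop}
\label{prop:layer}
There is $\ell_0>0$ such that for $\nu\in I$, $2\le L<\infty$, $\ell\le\ell_0$ and
all $f\in X_L$,
\begin{gather}
\label{eq:thetabounds}
\|\nabla\theta\|\lesssim\rho\ell^{-3/2},\qquad
\|\theta(\cdot,y)\|_{L^2(\T)}\lesssim\frac\rho\ell\Big(1+\frac{|y|}\ell\Big)^{1/2},\\
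\label{eq:thetadual}
\Big|\int\theta_xf\Big|\lesssim\rho\|f\|_*.
\end{gather}
Consider further a sequence along which $L_n\to\infty$, $\ell_n\to0$, $\rho_n>0$
and $\phi_n/\rho_n\rightharpoonup\phi_\infty$ in $X_\infty$. Then for every
$f\in\mathcal D$,
\begin{align}
\label{eq:limits}
\frac1{\rho_n}\int\p_x\theta_n\,f\longrightarrow
\begin{cases}
\langle P_1\phi_\infty,f\rangle&\text{if }\rho_n^{3/2}/\eta_n\to0,\\
\langle P_0\phi_\infty,f\rangle&\text{if }\rho_n^{3/2}/\eta_n\to\infty.
\end{cases}
\end{align}
\end{prop}

We postpone its proof to Sections \ref{sec:bounds} and \ref{sec:limits}, and
first derive Theorem \ref{thm:wide}. The next lemma shows that solutions cannot
escape to the walls as the channel widens.

\begin{lem}
\label{lem:compact}
Let $\nu_n\in I$, $L_n<\infty$ and $\phi_n\in X_{L_n}$ with $\|\phi_n\|_X=1$.
Suppose that $|\langle A\phi_n,f\rangle|\le C\|f\|_*$ for all $f\in X_{L_n}$,
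where $A$ is taken with $\nu=\nu_n$. Then a subsequence converges, weakly in
$X_\infty$ and strongly in $H^{7/4}(\T\times\R)$, to a non-zero limit.
\end{lem}

\begin{proof}
We test with $f=\tanh(y)\,\p_x^{-1}\phi_n\in X_{L_n}$, where $\p_x^{-1}$ is the
antiderivative with zero mean. Since $\|f\|_X\lesssim1$, we obtain
$|\int y\tanh(y)\phi_n\Delta\phi_n|\lesssim1$. As $(y\tanh y)''$ is bounded,
integration by parts yields
\begin{align*}
\int y\tanh(y)|\nabla\phi_n|^2\lesssim1.
\end{align*}
Also $\|\phi_n(\cdot,y)\|_{L^2(\T)}\le\|\p_x\phi_n(\cdot,y)\|_{L^2(\T)}$. By
Rellich's theorem a subsequence therefore converges in $H^1(\T\times\R)$, and by
interpolation in $H^{7/4}$. Testing with $\phi_n$ gives
\begin{align}
\label{eq:garding}
\nu_n\|\phi_n\|_X^2=\int\p_x\phi_n\p_y\phi_n+\langle A\phi_n,\phi_n\rangle.
\end{align}
If the limit were zero, the right-hand side would tend to zero. This contradicts
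$\nu_n\ge\nu_1$.
\end{proof}

\begin{prop}
\label{prop:nozero}
There is $0<\epsilon<\min(\ell_0,\frac12)$ such that the following holds for
$\nu\in I$ and $1/\epsilon\le L<\infty$.
\begin{enumerate}
\item The operator $A-\alpha P_\mu:X_L\to X_L'$ is invertible for all $\mu$ as in
Lemma \ref{lem:kernel}.
\item The solution $\chi\in X_L$ of
$(A-\alpha P_1)\chi=2\pi\alpha\cos(x)\delta_0(y)$ satisfies $\chi_1(0)>1$.
\item Let $\phi\in X_L\setminus\{0\}$ with $\ell\le\epsilon$. Suppose that either
$\rho^{3/2}\le\epsilon\eta$ and $\iota=1$, or $\eta\le\epsilon\rho^{3/2}$ and
$\iota=0$. Then for all $\tau\in[0,1]$,
\begin{align*}
A\phi\ne\tau\big(N(\phi)+\alpha\theta[\phi]_x\big)+(1-\tau)\alpha P_\iota\phi.
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
For finite $L$ the space $X_L$ embeds compactly into $H^{7/4}$. Thus
$A-\alpha P_\mu$ is a compact perturbation of $\nu\Delta^2$, and in (1) it
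suffices to prove injectivity.

Suppose that (1) or (3) fails for a sequence $\epsilon_n\to0$, with non-zero
solutions $\phi_n$. Passing to a subsequence, we may assume that $\nu$, $\mu$ and
$\tau$ converge and that $\iota$ is fixed. By \eqref{eq:Pbound}, \eqref{eq:N} and
\eqref{eq:thetadual}, Lemma \ref{lem:compact} applies to $\phi_n/\rho_n$. We
obtain a limit $\phi_\infty\ne0$. We test the equations with $f\in\mathcal D$,
divide by $\rho_n$, and pass to the limit. In case (1) this gives
$A\phi_\infty=\alpha P_\mu\phi_\infty$. In case (3), \eqref{eq:N} and
\eqref{eq:limits} give $A\phi_\infty=\alpha P_\iota\phi_\infty$. Both contradict
Lemma \ref{lem:kernel}~(1).

Suppose that (2) fails along a sequence $\chi^n$ with $L_n\to\infty$. If
$\|\chi^n\|_X$ is unbounded, we normalize and reach the same contradiction.
Otherwise a weak limit solves the equation in Lemma \ref{lem:kernel}~(2). Then
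$\chi^n_1(0)$ converges along a subsequence to a number larger than $1$, which is
again a contradiction.
\end{proof}

Comparing the degree at small and at large amplitude is a classical device
\cite{Kra64}. We use only the additivity, homotopy invariance and product
formula of the Leray-Schauder degree \cite[Chapter 2]{Dei85}.

\begin{proof}[Proof of Theorem \ref{thm:wide}]
\underline{The case $L<\infty$:}
Let $L_0=1/\epsilon$ and $\eta_0=\epsilon^4$, and set
\begin{align*}
\rho_-=(\epsilon\eta)^{2/3}<\rho_+=(\eta/\epsilon)^{2/3}.
\end{align*}
Then $\ell\le\epsilon$ whenever $\rho\le\rho_+$. With
$J=(\nu\Delta^2)^{-1}:X_L'\to X_L$, define
\begin{align*}
\mathcal F(\phi)=J\big(A\phi-N(\phi)-\alpha\theta[\phi]_x\big),\qquad
\mathcal L_\mu=J(A-\alpha P_\mu).
\end{align*}
These maps are of the form identity plus compact. Let $B_\pm$ be the ball of
radius $\rho_\pm$ in $X_L$. By Proposition \ref{prop:nozero}~(3) and (1),
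\begin{align*}
\deg(\mathcal F,B_-,0)=\deg\mathcal L_1\in\{\pm1\},\qquad
\deg(\mathcal F,B_+,0)=\deg\mathcal L_0=\deg\mathcal L_{(0,1,1,\dots)}.
\end{align*}
The last equality uses the homotopy $\mu=(0,\tau,\tau,\dots)$.

For $\phi\in X_L$ the number $\phi_1(0)$ is real. So \eqref{eq:P} gives
\begin{align*}
\mathcal L_{(0,1,1,\dots)}\phi=\mathcal L_1\big(\phi-\phi_1(0)\chi\big),
\end{align*}
with $\chi$ as in Proposition \ref{prop:nozero}~(2). The map
$\phi\mapsto\phi-\phi_1(0)\chi$ has degree $\sgn(1-\chi_1(0))=-1$. Hence the
degrees of $\mathcal F$ on $B_-$ and $B_+$ have opposite signs, and $\mathcal F$
has a zero with $\rho_-<\rho<\rho_+$.

The bounds now follow from \eqref{eq:N} and \eqref{eq:thetabounds}. Since
$\int U'dy=0$, we also have
\begin{align*}
\langle N(\phi),\phi\rangle=-\int U\phi_x\Delta\phi=\int U'\phi_x\phi_y
=-2\pi\nu\int|U'|^2dy\le0.
\end{align*}
Together with \eqref{eq:energytheta} and \eqref{eq:garding}, this proves
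\eqref{eq:production}.

\underline{The case $L=\infty$:}
Fix $\nu$ and $\eta$, and take the solutions just constructed for $L_n\to\infty$.
By Lemma \ref{lem:compact}, \eqref{eq:N} and \eqref{eq:thetabounds}, along a
subsequence $\phi_n\to\phi$ in $H^{7/4}$, $U_n\to U$ locally uniformly, and
$\theta_n\rightharpoonup\theta$ in $H^1_{\mathrm{loc}}$. This suffices to pass to
the limit in the equations, including $\nu U''=Q'$. The upper bounds and
\eqref{eq:production} persist by lower semicontinuity. The lower bound follows
from
\begin{align*}
\|\Delta\phi\|^2\ge\int\phi_x\phi_y=\lim_n\int\p_x\phi_n\p_y\phi_n\ge\nu\rho_-^2.
\end{align*}

Finally, $u$ is bounded in $H^1$ on the strips $\T\times(n,n+1)$, uniformly in
$n$. The operator $y\p_x$ is skew-symmetric, commutes with cut-offs in $y$, and
satisfies $[\p_y,y\p_x]=\p_x$. Therefore the usual interior energy estimates for
$\omega$, for $\theta$ minus a constant, and for their derivatives hold on these
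strips with constants independent of $n$. Summing over $n$ gives
$\omega,\nabla\theta\in H^N$ by induction on $N$.
\end{proof}

\subsection{Bounds on the Temperature}
\label{sec:bounds}

\begin{proof}[Proof of \eqref{eq:thetabounds} and \eqref{eq:thetadual}]
Let $E=\|\nabla\theta\|$. We repeatedly use $\rho\le\ell^2$ and $\eta\le\ell^3$.

\underline{The size of $\theta$ in the layer:}
Let $\kappa(y)=\ell^{-1}\kappa_0(y/\ell)$, where $\kappa_0\in C_c^\infty((1,2))$ is
non-negative with integral $1$. Put $m(x)=\int\theta\kappa\,dy$. Multiplying
\eqref{eq:theta} by $\kappa/y$ and integrating in $y$ gives
\begin{align*}
\p_x\Big(m-\eta\int\theta_x\frac\kappa y\,dy\Big)
=\int\big(\phi_x-\{\psi,\theta\}\big)\frac\kappa y\,dy
-\eta\int\theta_y\Big(\frac\kappa y\Big)'dy.
\end{align*}
By \eqref{eq:N}, the right-hand side is bounded in $L^1(\T)$ by a multiple of
\begin{align*}
\rho/\ell+\rho\ell^{-3/2}E+\eta\ell^{-5/2}E\lesssim\rho/\ell+\ell^{1/2}E.
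\end{align*}
The term subtracted from $m$ is $O(\eta\ell^{-3/2}E)$ in $L^2(\T)$. Since
$\theta_=$ is odd, the mean of $m$ is $O(\ell^{1/2}E)$. Thus
$\|m\|_{L^2(\T)}\lesssim\rho/\ell+\ell^{1/2}E$. Integrating $\theta_y$, we obtain
\begin{align}
\label{eq:slice}
\|\theta(\cdot,y)\|_{L^2(\T)}\lesssim\rho/\ell+(\ell+|y|)^{1/2}E.
\end{align}

\underline{Splitting $\theta_x$:}
For $1\le R\le1/\ell$ let $\zeta_R(y)=\zeta(y/(R\ell))$. For $f\in X_L$ we test
\eqref{eq:theta} with $f\zeta_R/y$ and find
\begin{align}
\label{eq:split}
\int\theta_xf=-\int\theta f_x(1-\zeta_R)+\int\phi_xf\frac{\zeta_R}y+\mathcal R,
\end{align}
where
\begin{align*}
\mathcal R=-\int\{\psi,\theta\}f\frac{\zeta_R}y
-\eta\int\nabla\theta\cdot\nabla\Big(f\frac{\zeta_R}y\Big).
\end{align*}
By \eqref{eq:sob} and \eqref{eq:N},
\begin{align}
\label{eq:rem}
|\mathcal R|\lesssim\big(\rho(R\ell)^{-1/2}+\eta(R\ell)^{-3/2}\big)E\|f\|_*
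\lesssim R^{-1/2}\ell^{3/2}E\|f\|_*.
\end{align}
We take $R=1$. The first term of \eqref{eq:split} is estimated by
\eqref{eq:slice} and \eqref{eq:sob}, and the second by \eqref{eq:j}. This gives
\begin{align}
\label{eq:predual}
\Big|\int\theta_xf\Big|\lesssim(\rho+\ell^{3/2}E)\|f\|_*.
\end{align}
All claims now follow once we show that $\ell^{3/2}E\lesssim\rho$.

\underline{The case $\ell^3=\eta$:}
By \eqref{eq:energytheta} and \eqref{eq:predual} with $f=\phi$, we have
$\ell^3E^2\lesssim(\rho+\ell^{3/2}E)\rho$. Hence $\ell^{3/2}E\lesssim\rho$.

\underline{The case $\ell^2=\rho$:}
Here we have to show that $E^2\lesssim\ell$. Let $\Psi=y^2/2+\psi$ and
$B=y+\theta$, so that
\begin{align}
\label{eq:full}
\{\Psi,B\}=\eta\Delta B.
\end{align}
Suppose that $b\in H^1$ satisfies $\{\Psi,b\}=0$, and $b=\pm L$ on the walls.
Testing \eqref{eq:full} with $B-b\in H^1_0$, the transport term vanishes. Hence
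$\int\nabla B\cdot\nabla(B-b)=0$. Since $y$ is harmonic, this means
$\int\nabla\theta\cdot\nabla(\theta-(b-y))=0$, and so
\begin{align}
\label{eq:var}
E\le\|\nabla(b-y)\|.
\end{align}

We construct such a function $b$. We have $|\psi|\lesssim\rho+\rho^2|y|$. For a
large constant $C_0$ and small $\ell_0$, this implies
$2|\psi|\le\frac12\max(y^2,C_0^2\ell^2)$. Let $r=\sqrt{2\max(\Psi,0)}$ and
\begin{align*}
b_0=\sgn(y)\,r\,\zeta\Big(\frac r{2C_0\ell}\Big).
\end{align*}
This function vanishes for $|y|\le C_0\ell$ and is a smooth function of $\Psi$ on
each side. Thus $\{\Psi,b_0\}=0$.

For $|y|\le6C_0\ell$ we have $|\nabla b_0|\lesssim1+|\nabla\psi|/\ell$. For
$|y|\ge6C_0\ell$ we have $b_0=\sgn(y)r$, and
\begin{align*}
|\nabla(b_0-y)|\le\Big|\frac{|y|}r-1\Big|+\frac{|\nabla\psi|}r
\lesssim\frac\rho{y^2}+\frac{\rho^2+|\nabla\psi|}{|y|}.
\end{align*}
With \eqref{eq:N} this gives $\|\nabla(b_0-y)\|^2\lesssim\ell$. On the walls $b_0$
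takes constant values $\pm L'$ with $|L'-L|\lesssim\rho^2$. Hence $b=(L/L')b_0$ is
admissible and satisfies $\|\nabla(b-y)\|^2\lesssim\ell+\rho^4/L\lesssim\ell$. We
conclude by \eqref{eq:var}.
\end{proof}

\subsection{The Two Critical Layer Limits}
\label{sec:limits}

\begin{proof}[Proof of \eqref{eq:limits}]
We omit the index $n$ on $\rho,\ell,\eta,\psi$ and pass to subsequences freely.
Let $\Phi(x)=\phi_\infty(x,0)\in H^1(\T)$ and
\begin{align*}
\vartheta_n(x,Y)=\frac\ell\rho\,\theta_n(x,\ell Y).
\end{align*}
By \eqref{eq:thetabounds},
\begin{align*}
\|\p_Y\vartheta_n\|+\|\ell\p_x\vartheta_n\|\lesssim1,\qquad
\|\vartheta_n(\cdot,Y)\|_{L^2(\T)}\lesssim(1+|Y|)^{1/2}.
\end{align*}
So, weakly in $L^2_{\mathrm{loc}}$, we have $\vartheta_n\rightharpoonup\vartheta$,
$\p_Y\vartheta_n\rightharpoonup\vartheta_Y$ and
$\ell\p_x\vartheta_n\rightharpoonup0$. By \eqref{eq:N} and the compactness of the
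Sobolev and trace embeddings,
\begin{align}
\label{eq:traces}
\begin{split}
\rho^{-1}\psi(x,\ell Y)&\to\Phi(x)\quad\text{locally uniformly},\\
\rho^{-1}(\nabla\psi)(x,\ell Y)&\to\nabla\phi_\infty(x,0)
\quad\text{in }L^2_{\mathrm{loc}}.
\end{split}
\end{align}
In the new variables, \eqref{eq:theta} reads
\begin{align}
\label{eq:inner}
Y\p_x\vartheta_n+\frac{\psi_y}{\ell^2}\,\ell\p_x\vartheta_n
-\frac{\psi_x}{\ell^2}\p_Y\vartheta_n
-\frac\eta{\ell^3}(\p_Y^2+\ell^2\p_x^2)\vartheta_n=\frac{\psi_x}\rho.
\end{align}
We divide \eqref{eq:split} by $\rho$ and let $n\to\infty$ with $R$ fixed. By
\eqref{eq:j}, \eqref{eq:rem} and \eqref{eq:thetabounds},
\begin{align}
\label{eq:IR}
\limsup_{n\to\infty}\Big|\frac1\rho\int\p_x\theta_n\,f
-\langle P_0\phi_\infty,f\rangle-\mathcal I_R\Big|\lesssim R^{-1/2}\|f\|_*,
\end{align}
where
\begin{align*}
\mathcal I_R=-\iint\vartheta(x,Y)f_x(x,0)\big(1-\zeta(Y/R)\big)\,dx\,dY.
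\end{align*}
It remains to compute the limit of $\mathcal I_R$ as $R\to\infty$.

\underline{The diffusive layer:}
If $\rho^{3/2}/\eta\to0$, then $\ell^3=\eta$ and $\rho/\ell^2\to0$. So
\eqref{eq:inner} gives $Y\vartheta_x-\vartheta_{YY}=\Phi'$. For $k\ge1$ the
tempered distribution $\hat\vartheta_k$ therefore solves
\begin{align*}
-k\p_\xi\hat\vartheta_k+\xi^2\hat\vartheta_k=2\pi ik\Phi_k\delta_0.
\end{align*}
The homogeneous solution $e^{\xi^3/(3k)}$ is not tempered. Hence
$\hat\vartheta_k=2\pi i\Phi_ke^{\xi^3/(3k)}1_{\xi<0}$. As $\zeta$ is even,
$\int\vartheta_k(1-\zeta(Y/R))dY$ converges to the mean of the one-sided limits of
$\hat\vartheta_k$ at $0$, which is $\pi i\Phi_k$. Thus
\begin{align*}
\mathcal I_R\to-\pi\int_\T\sum_k|k|\Phi_ke^{ikx}f(x,0)\,dx
=\langle(P_1-P_0)\phi_\infty,f\rangle.
\end{align*}

\underline{The nonlinear layer:}
If $\rho^{3/2}/\eta\to\infty$, then $\ell^2=\rho$ and $\eta/\ell^3\to0$. By
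\eqref{eq:traces} and \eqref{eq:inner}, the function $\beta=Y+\vartheta$ solves
\begin{align}
\label{eq:transport}
Y\beta_x-\Phi'\beta_Y=0.
\end{align}
The part $\beta^e$ of $\beta$ which is even in $Y$ solves the same equation, and
it coincides with the even part of $\vartheta$. We show that $\beta^e$ is
constant. Then $\mathcal I_R=0$ for every $R$, which completes the proof. The
argument is a weak form of Batchelor's \cite{Bat56}, and it needs no assumption on
the shape of $\Phi$.

Let $H=Y^2/2+\Phi(x)$. On the open set $D=\{(x,h):h>\Phi(x)\}$ define
\begin{align*}
e(x,h)=\beta^e\big(x,\sqrt{2(h-\Phi(x))}\big),\qquad
\p_he=\beta^e_Y/Y\in L^2_{\mathrm{loc}}(D).
\end{align*}
For $\varphi\in C_c^\infty(D)$, the function $\varphi(x,H)1_{Y>0}$ is continuous,
compactly supported and in $H^1$, and its $Y$-derivative is bounded. It is thus an
admissible test function in \eqref{eq:transport}. Since
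$(Y\p_x-\Phi'\p_Y)\varphi(x,H)=Y\varphi_x(x,H)$, we obtain
$\iint e\varphi_x\,dx\,dh=0$. Therefore, for almost every $h$,
\begin{align}
\label{eq:const}
\p_he(\cdot,h)\text{ is constant on each component of }\{\Phi<h\}\subset\T.
\end{align}

Next we use the diffusion. Let $h_1\in\mathbb Q$, let $\mathcal J_1$ be a
component of $\{\Phi<h_1\}$, and let $\mathcal C=\{x\in\mathcal J_1,\ H<h_1\}$.
Let $F$ be smooth with $F'\in C_c^\infty((-\infty,h_1))$ and $F(h_1)=0$. The
functions
\begin{align*}
H_n=\rho^{-1}\Psi(x,\ell Y)=Y^2/2+\rho^{-1}\psi(x,\ell Y)
\end{align*}
converge to $H$ locally uniformly. So for large $n$ the function
$F(H_n)1_{\mathcal C}$ lies in $H^1$ and has compact support in $\mathcal C$. It is
constant along the streamlines of $\Psi$. When we test \eqref{eq:full} with it, the
transport term therefore vanishes exactly. Dividing by $\eta$, we are left with
\begin{align*}
\iint_{\mathcal C}F'(H_n)\Big[(1+\p_Y\vartheta_n)\Big(Y+\frac{\psi_y}\ell\Big)
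+\ell\p_x\vartheta_n\frac{\psi_x}\ell\Big]dx\,dY=0.
\end{align*}
Since $\nabla\psi/\ell\to0$ in $L^2_{\mathrm{loc}}$, the limit is
$\iint_{\mathcal C}F'(H)Y\beta_Y=0$. Only $\beta^e$ contributes to this integral.
We change variables from $Y>0$ to $h$. As $F'$ is arbitrary, it follows that
\begin{align}
\label{eq:flux}
\int_{\mathcal J_1\cap\{\Phi<h\}}\p_he(x,h)\sqrt{2(h-\Phi(x))}\,dx=0
\end{align}
for almost every $h<h_1$.

There are countably many pairs $(h_1,\mathcal J_1)$, and $\Phi$ has at most
countably many local maximum values. Hence almost every $h$ has the following
properties. It is not a local maximum value, \eqref{eq:const} holds, the integrand
in \eqref{eq:flux} is integrable on $\{\Phi<h\}$, and \eqref{eq:flux} holds for all
pairs with $h_1>h$.

Fix such an $h$ and a component $\mathcal J$ of $\{\Phi<h\}$. Arbitrarily close to
each endpoint of $\mathcal J$ there are points with $\Phi>h$. So the components
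$\mathcal J_1\supset\mathcal J$ decrease to $\overline{\mathcal J}$ as
$h_1\downarrow h$. By dominated convergence, the integral in \eqref{eq:flux}
vanishes when taken over $\mathcal J$ alone. By \eqref{eq:const}, this forces
$\p_he(\cdot,h)=0$ on $\mathcal J$.

Thus $\beta^e_Y=0$ almost everywhere, and then $\beta^e_x=0$ by
\eqref{eq:transport}. So $\beta^e$ is constant, as claimed.
\end{proof}

\section{From Wide Channels to Subcritical Transition}
\label{sec:final}

It remains to return to the original variables and to verify that the laminar
state is locally attracting.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\nu_0$ is small, there are at least $c\nu^{-1/2}$ integers $k$ with
$\nu k^2\in I$, and all of them satisfy $k\ge L_0$. Let $\Pra_0=\nu_2/\eta_0$. For
each such $k$ we then have $\eta k^2=\nu k^2/\Pra\le\eta_0$.

Let $(\tilde\psi,\tilde\theta)$ be given by Theorem \ref{thm:wide}, with viscosity
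$\nu k^2$, diffusivity $\eta k^2$, and $L=k$ or $L=\infty$. Then
\begin{align*}
\psi(x,y)=k^{-2}\tilde\psi(kx,ky),\qquad \theta(x,y)=k^{-1}\tilde\theta(kx,ky)
\end{align*}
is a steady solution with parameters $\nu,\eta$ in the no-slip channel or on
$\T\times\R$, respectively. This scaling multiplies $\|\omega\|$ and
$\|\nabla\theta\|$ by $k^{-1/2}$, and $\|u_=\|_{L^\infty}$ by $k^{-1}$. Since $k$
is comparable to $\nu^{-1/2}$ and $\eta k^2$ to $\Pra^{-1}$, the stated bounds
follow.

Let $2\pi/n$ be the minimal period of $\tilde\phi=\tilde\psi_{\neq}\neq0$. By
\eqref{eq:production},
\begin{align*}
\nu_1\|\Delta\tilde\phi\|^2\le\|\nabla\tilde\phi\|^2
\le n^{-2}\|\Delta\tilde\phi\|^2,
\end{align*}
so $n\le\nu_1^{-1/2}$. The minimal period of $\psi$ is $2\pi/(nk)$. Hence each
minimal period arises from at most $\nu_1^{-1/2}$ values of $k$. After decreasing
$c$, we obtain $c\nu^{-1/2}$ different ones.
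\end{proof}

The last proof combines the energy $\|\omega\|^2+\alpha\|\nabla\theta\|^2$ of
\cite{Zil21} with a bounded Fourier weight of the type used in \cite{BVW18}. Here
constants may depend on $\alpha$, $\nu$ and $\eta$.

\begin{proof}[Proof of Proposition \ref{prop:local}]
The perturbation solves
\begin{align*}
(\dt+y\p_x+u\cdot\nabla)\omega=\nu\Delta\omega-\alpha\theta_x,\qquad
(\dt+y\p_x+u\cdot\nabla)\theta=\eta\Delta\theta+\psi_x.
\end{align*}
For $k\ne0$ let $a=k^2+\xi^2$ and $m=\exp(\eta^{-1}\arctan(\xi/k))$, and define
\begin{align*}
\mathcal E=\sum_{k\ne0}\int m\big(|\hat\omega_k|^2+\alpha a|\hat\theta_k|^2\big)d\xi,
\qquad
\mathcal G=\|\nabla\omega_{\neq}\|^2+\|\Delta\theta_{\neq}\|^2\gtrsim\mathcal E.
\end{align*}
In $d\mathcal E/dt$ the two coupling terms cancel. The operator $y\p_x$ multiplies
the two densities by $-k^2/(\eta a)$ and $-k^2/(\eta a)-2k\xi/a$, respectively. The
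second factor is at most $\eta\xi^2/a\le\eta a$, so it is absorbed by half of the
diffusion.

We write $u=(U,0)+u_{\neq}$ and use
$\|u_{\neq}\|_{L^\infty}\lesssim\|\nabla\omega_{\neq}\|$. After one integration by
parts in the vorticity term, the nonlinear contributions are bounded by a multiple
of
\begin{align*}
\|U\|_{L^\infty}\mathcal G
+\|u_{\neq}\|_{L^\infty}\big(\|\omega\|+\|\nabla\theta\|\big)\mathcal G^{1/2}
\lesssim S\mathcal G.
\end{align*}
Thus $\frac{d}{dt}\mathcal E+c\mathcal G\le CS\mathcal G$. As long as
$S\le c/(2C)$, it follows that $\mathcal E$ decays exponentially and that
$\int_0^t\mathcal G\lesssim\mathcal E(0)$.

The averages solve
\begin{align*}
(\dt-\nu\p_y^2)U=-(u_2\omega_{\neq})_=,\qquad
(\dt-\eta\p_y^2)\theta_==-(u_{\neq}\cdot\nabla\theta_{\neq})_=,
\end{align*}
and $\omega_==U_y$. The first right-hand side is $O(\mathcal G)$ in $L^\infty$, and
both are $O(S\mathcal G^{1/2})$ in $L^2$. The maximum principle and the energy
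estimate give
\begin{align*}
\|U(t)\|_{L^\infty}\le\|U(0)\|_{L^\infty}+C\int_0^t\mathcal G,\qquad
\frac d{dt}\big(\|\omega_=\|^2+\|\p_y\theta_=\|^2\big)\lesssim S^2\mathcal G.
\end{align*}
Hence $S(t)\lesssim S(0)$ as long as $S\le c/(2C)$. For small $\epsilon$, a
continuity argument extends this to all times.
\end{proof}

\end{document}
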